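\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}

\title{On the limit law of the quenched return probability\\ on Galton--Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the simple random walk on a supercritical Galton--Watson tree, conditioned on non-extinction, whose offspring distribution has finite mean and allows leaves or vertices with one child. Earlier work describes the return probability on the logarithmic scale, where it decays with exponent $1/3$. We prove that the quenched return probability, divided by the degree of the root and by a deterministic sequence, converges in law to the inverse square of a standard Gaussian. The limit is independent of the tree and is the same for all such offspring distributions. We also identify the limit of the whole heat kernel. The random-walk bridge turns out to select its direction with Poisson--Dirichlet weights of parameter $1/2$, and the ratio limit property fails on almost every tree. The limit law carries over to the giant component of the Erd\H{o}s--R\'enyi graph for all times $1\ll t\ll\log^3 n$.
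\end{abstract}

\section{Introduction and results}

A supercritical Galton--Watson tree is the simplest random graph of exponential growth, and it describes the neighbourhood of a typical vertex in a sparse Erd\H{o}s--R\'enyi graph \cite{Hof,LP}. The simple random walk on it moves away from the root at positive speed \cite{LPP}. The probability of a return, in contrast, is governed by rare thin pieces of the tree, and it encodes the bottom of the spectrum of the Laplacian.

Let $\{p_j\}_{j\ge0}$ be an offspring distribution with mean $m\in(1,\infty)$, generating function $f$ and extinction probability $q<1$. We realise trees as sets of finite words and write $\TT$ for the Polish space of locally finite trees. The root is $o$. A vertex $x$ of $T\in\TT$ has generation $|x|$, parent $x^-$ and $Z_x$ children, and $T_x$ is the subtree rooted at $x$. The subtrees of the children of the root are $T_1,\dots,T_{Z_o}$. We denote the Galton--Watson law by $\PP$ and its conditioning on non-extinction by $\PP_\infty$. The corresponding expectations are $\EE$ and $\EE_\infty$.

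Let $P_x$ be the law of the simple random walk $\{X_n\}_{n\ge0}$ on an infinite tree $T$, started at $x$. The heat kernel, and a version of it from which parity has been removed, are
\[
u_n(x,y):=\frac{P_x[X_n=y]}{\deg(y)},\qquad k_t(x,y):=u_{2t}(x,y)+u_{2t+1}(x,y).
\]
The quenched return probability, normalised by the degree, and the annealed return probability are
\[
U_t:=k_t(o,o)=\frac{P_o[X_{2t}=o]}{\deg(o)},\qquad R_t:=\EE_\infty P_o[X_{2t}=o].
\]
Table~\ref{tab} lists the known bounds.

\begin{table}[ht]
\centering
\begin{tabular}{llll}
(a) & $p_0+p_1>0$: & $R_t\ge\exp(-Ct^{1/3})$ & \cite{Piau}\\
(b) & $p_0=0$: & $R_t\le\exp(-ct^{1/3})$ & \cite{Piau}\\
(c) & bounded support: & $U_t\le\exp(-ct^{1/3})$ almost surely & \cite{Vir,CP}\\
(d) & bounded support: & $R_t\le\exp(-ct^{1/3})$ & \cite{MS}\\
(e) & finite mean: & $R_t\le\exp(-ct^{1/3})$ & \cite{HMT}
\end{tabular}
\caption{Earlier results. Each bound holds for large $t$, with constants $c,C>0$ that do not depend on $t$.}
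\label{tab}
\end{table}

\begin{remark}
\begin{enumerate}[(i)]
\item The bound (d) is due to M\"uller and Stern. Its extension (e) to every supercritical offspring distribution with finite mean is due to Heydenreich, M\"uller and Terveer. If $p_0+p_1>0$, then (e) and a standard trapping argument give deterministic constants $c,C>0$ such that, $\PP_\infty$-almost surely,
\begin{equation}\label{bounds}
\exp(-Ct^{1/3})\le U_t\le\exp(-ct^{1/3})\qquad\text{for all large }t.
\end{equation}
The derivation is recalled in Appendix~\ref{app}. No other heat-kernel estimate will be needed.
\item These results leave open the behaviour of $U_t$ itself, as opposed to that of its logarithm. They also do not tell how the heat kernel depends on its two arguments, or which way the walk goes when it is conditioned to return. The maximal displacement of this bridge was studied by Rosenberg \cite{Ros}.
\item If $p_0=p_1=0$, the return probability decays exponentially. We do not treat that case.
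\end{enumerate}
\end{remark}

We answer the questions in (ii) by limit theorems. The proofs do not locate the traps of the tree, and they proceed in two steps. First, \eqref{bounds} and log-convexity imply that a return after a long time is achieved by one long excursion. This is the principle behind the theory of subexponential sequences \cite{CNW,EPit}. It yields, almost surely, the recursion
\begin{equation}\label{heur}
U_t(T)\sim\sum_{i}\theta_i^2\,U_t(T_i)\qquad(t\to\infty),
\end{equation}
where the sum is over the infinite subtrees $T_i$, and $\theta_i$ is the harmonic measure of $T_i$. The recursion is a time-domain analogue, at the bottom of the spectrum, of the linearised resolvent equation in \cite{AAT}.

Second, we show that \eqref{heur} leaves room for only one limit law, up to scale. Since $\sum_i\theta_i=1$, the one-sided stable law of index $1/2$ is a candidate. For weights that are independent of the subtrees, such fixed points are classified in \cite{DL,ABM}. That theory does not apply here, because each $\theta_i$ depends on all the subtrees down to infinite depth. Theorem~\ref{rigid} below takes its place.

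Let $V_t$ be measurable functions of $T$ with values in a Polish space, and let $V$ be defined from $T$ and additional randomness. We say that $V_t\to V$ \emph{stably} if $(T,V_t)$ converges in law to $(T,V)$. The law of the first component does not vary, so bounded test functions then need only be measurable in $T$ and continuous in the second variable, see \cite{HL}.

\begin{theorem}\label{main}
Let $1<m<\infty$ and $p_0+p_1>0$, and define $b_t>0$ by $\EE_\infty\exp\big(-U_t/(2b_t)\big)=e^{-1}$. Then, under $\PP_\infty$,
\[
\frac{U_t}{b_t}\longrightarrow\frac1{\cN^{2}}\qquad\text{stably as }t\to\infty,
\]
where $\cN$ is a standard Gaussian variable independent of $T$. Moreover, $-\log b_t$ lies between two positive multiples of $t^{1/3}$ for large $t$.
\end{theorem}

The limit of the full heat kernel involves the boundary $\partial T$, the set of infinite rays from $o$. Let $g(x,y):=\sum_{n\ge0}u_n(x,y)$ be the Green function. The harmonic measure $\nu$ is the law of the ray to which the walk from $o$ converges. The Martin kernel is
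\[
K(x,\xi):=\frac{g(x,z^-)}{g(o,z^-)},\qquad x\in T,\ \xi\in\partial T,
\]
where $z$ is any vertex of $\xi$ with $|z|>|x|$. For a measure $M$ on $\partial T$, we write $M(z)$ for the mass of the rays through $z$.

Let $\Gamma_1<\Gamma_2<\dots$ be the points of a Poisson process of rate one on $(0,\infty)$. Given $T$ and these points, let $\xi_1,\xi_2,\dots$ be independent rays with law $\nu$, and put
\begin{equation}\label{Mdef}
M:=\frac2\pi\sum_{i\ge1}\Gamma_i^{-2}\,\delta_{\xi_i}.
\end{equation}
Given $T$, the masses of disjoint sets $B\subseteq\partial T$ are independent, with Laplace transforms $\exp(-\nu(B)\sqrt{2\lambda})$. Thus $M(B)$ has the law of $\nu(B)^2\cN^{-2}$. Families indexed by vertices carry the product topology, and entries that belong to words outside $T$ are set to zero.

\begin{theorem}\label{kernel}
Under the hypotheses of Theorem~\ref{main}, the following limits hold jointly and stably under $\PP_\infty$ as $t\to\infty$:
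\begin{align}
\Big(\frac{k_t(x,y)}{b_t}\Big)_{x,y\in T}&\longrightarrow\Big(\int_{\partial T}K(x,\xi)K(y,\xi)\,M(d\xi)\Big)_{x,y\in T},\label{limk}\\
\Big(P_o\big[X_t\in T_z\,\big|\,X_{2t}=o\big]\Big)_{z\in T}&\longrightarrow\Big(\frac{M(z)}{M(\partial T)}\Big)_{z\in T}.\label{limb}
\end{align}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item The weights $w_i:=\Gamma_i^{-2}/\sum_j\Gamma_j^{-2}$ have the Poisson--Dirichlet law with parameters $(1/2,0)$, and $\sum_iw_i^2$ has mean $1/2$ \cite{PY}. By \eqref{limb}, the bridge heads for the ray $\xi_i$ with probability $w_i$. For example, run two independent bridges on the same tree. Averaged over the tree, the probability that their midpoints have a common ancestor in generation $\ell$ tends to $1/2$ as first $t$ and then $\ell$ tend to infinity.
\item Poisson processes of weighted boundary points similar to \eqref{Mdef} arise as low-intensity limits of Poisson--Voronoi tessellations \cite{IPVT}. Here the traps play the role of the nuclei.
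\item The offspring distribution enters Theorem~\ref{main} only through $b_t$, which is asymptotically a universal multiple of the median of $U_t$. We do not evaluate $b_t$ beyond its exponent. The limit \eqref{limb} and the limit of $k_t/U_t$ do not involve $b_t$.
\end{enumerate}
\end{remark}

The limit law can also be read off from a single large graph.

\begin{theorem}\label{ER}
Let $m>1$, let $\mathcal C_n$ be the largest component of the Erd\H{o}s--R\'enyi graph $G(n,m/n)$, and let $b_t$ belong to the Poisson offspring distribution with mean $m$. For $v\in\mathcal C_n$ put $U_t(v):=P_v[X_{2t}=v]/\deg(v)$. If $t=t_n\to\infty$ and $t_n=o(\log^3n)$, then the empirical measure
\[
\frac1{\#\mathcal C_n}\sum_{v\in\mathcal C_n}\delta_{U_t(v)/b_t}
\]
converges weakly, in probability, to the law of $\cN^{-2}$.
\end{theorem}

The time scale $\log^3n$ cannot be improved. Indeed, $U_t(v)$ is at least the inverse of the total degree of $\mathcal C_n$, and this is much larger than $b_t$ once $t$ exceeds a large multiple of $\log^3n$. The three theorems are proved in Section~\ref{sec:proofs}.

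Davies \cite{Dav} conjectured that ratios of heat kernels on Riemannian manifolds converge as time tends to infinity. Kozma \cite{Koz} constructed a graph on which the analogous statement is false. Among Galton--Watson trees this behaviour is the rule.

\begin{corollary}\label{ratio}
Under the hypotheses of Theorem~\ref{main}, the following holds for $\PP_\infty$-almost every tree.
\begin{enumerate}[\upshape(i)]
\item Every point of $[0,\infty]$ is a limit point of $U_t/b_t$.
\item For every probability measure $\mu$ on $\partial T$, the kernel $\int K(x,\xi)K(y,\xi)\,\mu(d\xi)$ is a limit point of $k_t(x,y)/U_t$. In particular, $P_x[X_{2t}=x]/P_o[X_{2t}=o]$ does not converge if the edge $\{x^-,x\}$ separates two infinite parts of $T$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $V_t\to V$ be the convergence \eqref{limk}. Take an open set $O$ from a countable base, and let $A$ be the event that $V_t\in O$ for only finitely many $t$. Then
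\[
\PP_\infty[A,\,V\in O]\le\liminf_{t\to\infty}\PP_\infty[A,\,V_t\in O]=0 .
\]
Hence, almost surely, every point in the support of the conditional law of $V$ given $T$ is a limit point of $V_t$. In any generation, the masses $M(z)$ of the vertices with infinite $T_z$ are conditionally independent with support $[0,\infty)$. So this support contains $\int K(x,\xi)K(y,\xi)\,\mu(d\xi)$ for every finite measure $\mu$. This proves (i) and the first claim in (ii).

If both sides of $\{x^-,x\}$ are infinite, then both are transient. On the rays through $x$ we thus have $K(x,\cdot)=1/P_o[X\text{ hits }x]>1$. Since $K(x,\cdot)$ has $\nu$-mean one, it is not constant, and different point masses $\mu$ give different limit points.
\end{proof}

From here on we work under the following standing hypothesis.

\begin{assumption}
The offspring distribution satisfies $1<m<\infty$ and $p_0+p_1>0$.
\end{assumption}

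\section{Harmonic measure and cuts of the tree}

This section collects the properties of the random tree that enter the classification of limit laws. Every vertex counts as one of its own ancestors. An \emph{antichain} is a set of vertices none of which is an ancestor of another. A \emph{cut} is a finite antichain $L$ such that only finitely many vertices have no ancestor in $L$.

Attach an auxiliary parent $o^-$ to the root and call the enlarged tree $T^-$. For $x\in T$, let $a_x(t)$ be the probability that the walk on $T^-$, started at $x$, first reaches $x^-$ at time $2t+1$. This sequence depends only on $T_x$. Put
\[
F_x:=\sum_{t\ge0}a_x(t),\qquad\beta_x:=1-F_x,\qquad\sigma_x:=\sum_{z:\,z^-=x}\beta_z .
\]
By \eqref{bounds}, almost surely $\beta_x>0$ if and only if $T_x$ is infinite. Conditioning on the first step gives
\begin{equation}\label{firststep}
(Z_x+1)\,a_x(t)=1_{\{t=0\}}+\sum_{z:\,z^-=x}\ \sum_{j=0}^{t-1}a_z(j)\,a_x(t-1-j).
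\end{equation}
Summing over $t$, we find
\begin{equation}\label{Frec}
F_x=\frac1{1+\sigma_x},\qquad\beta_x=F_x\sigma_x .
\end{equation}

Let $\Pi_x$ be the product of the $F_v$ over the strict ancestors $v\in T$ of $x$, with $\Pi_o:=1$. This is the probability that the walk on $T^-$ from $x^-$ ever reaches $o^-$. Iterating \eqref{Frec} shows that
\begin{equation}\label{flow}
\beta_o=\sum_{x\in L}\Pi_x\beta_x\qquad\text{for every cut }L.
\end{equation}
On a transient tree we have $g(o,o)=1/\sigma_o$. The symmetry of $g$ and a decomposition at the last visit to $z^-$ then give, for $z\ne o$,
\begin{equation}\label{harm}
g(o,z^-)=\frac{\Pi_z}{\beta_o},\qquad\nu(z)=g(o,z^-)\,\beta_z .
\end{equation}
In particular, the children of the root have harmonic measures $\theta_i=\beta_i/\sigma_o$.

Since $\PP[\beta_o=0]=q$ and $f'(q)<1$, we can fix $\delta>0$ with $\rho:=f'(\PP[\beta_o<\delta])<1$. We call a vertex \emph{shielded} if it has a sibling $y$ with $\beta_y\ge\delta$.

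\begin{lemma}\label{shield}
There are $c_1,c_2>0$ such that, almost surely for all large $n$, every vertex $x$ with $|x|=n$ has at least $c_1n$ shielded ancestors and satisfies $\Pi_x\le e^{-c_2n}$.
\end{lemma}

\begin{proof}
Let $N(x)$ be the number of shielded ancestors of $x$. The subtrees that branch off the path from $o$ to $x$ are independent. Therefore, for $\vartheta\in(0,1)$,
\[
\EE\sum_{|x|=n}\vartheta^{N(x)}=\big(\rho+\vartheta(m-\rho)\big)^n .
\]
This decays exponentially if $\vartheta$ is small, and Markov's inequality and the Borel--Cantelli lemma give the first claim. By \eqref{Frec}, the parent $v$ of a shielded vertex has $F_v\le1/(1+\delta)$. Hence $\Pi_x\le(1+\delta)^{-N(x)}$.
\end{proof}

Let $L_n$ be the set of shielded vertices $x$ with $|x|>n$ that have no shielded strict ancestor beyond generation $n$. By Lemma~\ref{shield}, $L_n$ is almost surely a cut. On this cut the weight $\Pi_x$ depends only mildly on $T_x$, which leads to the next estimate. We write $\cF_n$ for the $\sigma$-field generated by the offspring numbers in the generations $0,\dots,n$.

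\begin{lemma}\label{line}
There is $C_1<\infty$ with the following property. Let $\chi:\TT\times(0,1]\to[0,\infty)$ be measurable and non-decreasing in its second argument, and suppose that $\EE\chi(T,r)\le Ar$ for all $r$. Then, for every $n$,
\[
\EE\Big[\sum_{x\in L_n}\chi(T_x,\Pi_x)\,\Big|\,\cF_n\Big]\le C_1A\;\EE[\beta_o\mid\cF_n].
\]
\end{lemma}

\begin{proof}
Fix a word $x$ with $|x|>n$. Let $\mathcal G_x\supseteq\cF_n$ be generated by the offspring numbers of the words that do not have $x$ as an ancestor. The event $\{x\in L_n\}$ belongs to $\mathcal G_x$. On this event, $T_x$ has the conditional law $\PP$ given $\mathcal G_x$.

Consider an excursion from $x^-$ of the walk on $T^-$. Let $\alpha/(Z_{x^-}+1)$ be the probability that it reaches $o^-$. Let $\gamma/(Z_{x^-}+1)$ be the probability that it avoids both $o^-$ and $T_x$ and never returns. It escapes inside $T_x$ with probability $\beta_x/(Z_{x^-}+1)$. Hence
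\[
\Pi_x=\frac{\alpha}{\alpha+\gamma+\beta_x}.
\]
The numbers $\alpha$ and $\gamma$ are $\mathcal G_x$-measurable, and $\gamma\ge\delta$ if $x$ is shielded. On $\{x\in L_n\}$, the $\mathcal G_x$-measurable variable $\overline\Pi_x:=\alpha/(\alpha+\gamma)$ therefore satisfies $\frac\delta{1+\delta}\overline\Pi_x\le\Pi_x\le\overline\Pi_x$. On this event we obtain
\[
\EE[\chi(T_x,\Pi_x)\mid\mathcal G_x]\le A\,\overline\Pi_x\le\frac{A(1+\delta)}{\delta\,\EE\beta_o}\;\EE[\Pi_x\beta_x\mid\mathcal G_x].
\]
Now condition on $\cF_n$, sum over $x$ and use \eqref{flow}.
\end{proof}

The next lemma goes in the opposite direction. It produces many independent subtrees whose weights are bounded from below. Fix $j_0$ such that $m_0:=\sum_{j\le j_0}jp_j>1$.

\begin{lemma}\label{explore}
There are $\eta>0$ and random finite antichains $B_N\subseteq T$, $N\ge1$, such that
\begin{enumerate}[\upshape(i)]
\item given $B_N$, the trees $T_x$, $x\in B_N$, are independent with law $\PP$;
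\item $\Pi_x\ge\eta/N$ for all $x\in B_N$;
\item $\liminf_{N\to\infty}\PP[\#B_N\ge\eta N]>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We reveal offspring numbers one at a time. After $i$ steps they are known on a set $A_i=\{x_1,\dots,x_i\}$. Let $\partial A_i$ be the set of children of vertices of $A_i$ that are not in $A_i$, with $\partial A_0:=\{o\}$. For $x\in\partial A_i$, let $e_i(x)$ be the probability that the walk on $T^-$, started at $o$, is at $x$ when it is first outside $A_i$. These numbers are determined by what has been revealed. We choose $x_{i+1}\in\partial A_i$ with maximal $e_i(x_{i+1})$, breaking ties lexicographically. The procedure stops only if the tree is exhausted.

A walk that never reaches $o^-$ leaves $A_i$ through $\partial A_i$. Moreover, for $i\ge1$, reversibility shows that $e_i(x)$ equals the probability that the walk from $x^-$ leaves $A_i$ at $o^-$. Thus, for all $i\ge0$,
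\begin{equation}\label{exit}
\sum_{x\in\partial A_i}e_i(x)\ge\beta_o,\qquad e_i(x)\le\Pi_x .
\end{equation}

Choose $\varepsilon>0$ with $\PP[\beta_o>2m\varepsilon]>0$. Let $B_N$ consist of those $x\in\partial A_N$ whose parent $x_i$ satisfies $Z_{x_i}\le j_0$ and $e_{i-1}(x_i)\ge\varepsilon/N$. If the procedure has stopped earlier, let $B_N$ be empty. The set $B_N$ is determined by the first $N$ steps, so (i) holds. For $x\in B_N$ with parent $x_i$, \eqref{exit} and $F_{x_i}\ge1/(Z_{x_i}+1)$ give
\[
\Pi_x=\Pi_{x_i}F_{x_i}\ge\frac{\varepsilon}{(j_0+1)N}.
\]

The revealed numbers $Z_{x_1},Z_{x_2},\dots$ are independent with law $\{p_j\}$, if we extend the sequence by independent copies in case the procedure stops. By the strong law of large numbers, almost surely on non-extinction and for all large $N$,
\[
\sum_{i\le N}Z_{x_i}\le2mN,\qquad\sum_{i\le N}Z_{x_i}1_{\{Z_{x_i}\le j_0\}}\ge\frac{m_0+1}2\,N .
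\]
The first inequality and \eqref{exit} give $e_{i-1}(x_i)\ge\beta_o/(2mN)$ for all $i\le N$. On the event $\{\beta_o>2m\varepsilon\}$, the second inequality then gives $\#B_N\ge(m_0-1)N/2$, because at most $N$ of the children counted there belong to $A_N$. The lemma follows with $\eta:=\min\{\varepsilon/(j_0+1),(m_0-1)/2\}$.
\end{proof}

Finally, consider the Markov chain that moves from an infinite tree $T$ to $T_i$ with probability $\theta_i$. It records the subtrees along a ray with law $\nu$. An invariant measure for this chain was found in \cite{LPP}, and explicit densities appear in \cite{Lin,Rou}. We include the short computation.

\begin{lemma}\label{invariant}
The chain has an invariant probability measure $\QQ$ that is equivalent to $\PP_\infty$ and has a bounded density with respect to it.
\end{lemma}

\begin{proof}
Let $T'$ be an independent tree with law $\PP$, and let $\beta'$ be its value of $\beta_o$. By \eqref{Frec}, the expression
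\[
\frac{\sigma_o\beta'}{\sigma_o+\beta'}=\Big(\frac1{\beta_o}+\frac1{\beta'}-1\Big)^{-1}\le1
\]
is symmetric in $T$ and $T'$. It is read as zero if one of the trees is finite. Let $\kappa(T)$ be its mean over $T'$, which is positive exactly when $\beta_o>0$. For bounded measurable $\chi$,
\[
\EE\Big[\kappa(T)\sum_i\theta_i\chi(T_i)\Big]=\EE\sum_i\frac{\beta_i\beta'}{\sigma_o+\beta'}\,\chi(T_i)=\EE\sum_i\frac{\beta_i\beta'}{\sigma_o+\beta'}\,\chi(T')=\EE[\kappa(T')\chi(T')].
\]
In the middle step we exchanged $T_i$ and $T'$, which leaves $\sigma_o+\beta'$ unchanged. We take for $\QQ$ the normalisation of $\kappa\,\PP$.
\end{proof}

\section{Heat-kernel asymptotics from one long excursion}

In this section $T$ is a fixed infinite tree that satisfies \eqref{bounds}, and constants may depend on $T$. We put $\phi(t):=P_o[X_{2t}=o]$. A \emph{moment sequence} is a sequence $\int s^{2t}\,\mu(ds)$, $t\ge0$, where $\mu$ is a finite measure on $[-1,1]$. Such sequences are non-increasing and log-convex, and $\phi$ is one of them by the spectral theorem.

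Let $\cS$ be the vector space of sequences $a$ with
\[
a(t)=O(\phi(t))\qquad\text{and}\qquad a(t+1)-a(t)=o(\phi(t)).
\]
These sequences are summable, and we write $\hat a:=\sum_ta(t)$. The first lemma is a form of the criterion for subexponentiality in \cite{EPit}.

\begin{lemma}\label{conv}
We have $\phi(t+1)/\phi(t)\to1$. Moreover, for $a,b\in\cS$,
\[
\sum_{j=0}^ta(j)\,b(t-j)=\hat a\,b(t)+\hat b\,a(t)+o(\phi(t)).
\]
\end{lemma}

\begin{proof}
The sequence $Q:=-\log\phi$ is concave and non-decreasing, with $Q(0)=0$. By \eqref{bounds}, its increments $d_j:=Q(j+1)-Q(j)$ satisfy $d_j\le Q(j)/j=O(j^{-2/3})$. This proves the first claim.

For $t\ge2j$, concavity gives $Q(t)-Q(t-j)\le jd_j$. It also gives $Q(j)-jd_j\ge Q(i)-id_j$ for every $i$. We choose $i=\lceil j^{2/3}\rceil$ and use \eqref{bounds} again to obtain
\[
\gamma_j:=\sup_{t\ge2j}\frac{\phi(j)\,\phi(t-j)}{\phi(t)}\le\exp\big(-Q(j)+jd_j\big)=O\big(\exp(-cj^{2/9})\big).
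\]
So the $\gamma_j$ are summable. In the sum
\[
\sum_{j\le t/2}a(j)\,\frac{b(t-j)-b(t)}{\phi(t)},
\]
each term tends to zero as $t\to\infty$ and is bounded by a constant times $\gamma_j$. By dominated convergence, $\sum_{j\le t/2}a(j)b(t-j)=\hat a\,b(t)+o(\phi(t))$. The other half of the convolution is treated in the same way, with $a$ and $b$ exchanged.
\end{proof}

\begin{lemma}\label{member}
The sequences $t\mapsto k_t(x,y)$ and $t\mapsto a_x(t)$ belong to $\cS$ for all $x,y\in T$.
\end{lemma}

\begin{proof}
A moment sequence $a$ satisfies $0\le a(t)-a(t+1)\le\varepsilon a(t)+a(0)(1-\varepsilon)^t$ for every $\varepsilon\in(0,1)$. Since $\phi$ decays subexponentially, every moment sequence that is $O(\phi)$ lies in $\cS$.

Prepending the geodesic from $o$ to $x$ and appending the geodesic from $y$ to $o$ shows that $k_t(x,y)=O(\phi(t))$. By polarisation, $u_{2t}(x,y)$ is a difference of two moment sequences, each bounded by $u_{2t}(x,x)+u_{2t}(y,y)$. So it lies in $\cS$. The same holds for $u_{2t+1}(x,y)$, which is the average of $u_{2t}(x',y)$ over the neighbours $x'$ of $x$.

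Finally, $(Z_x+1)a_x(t)$ is the probability that the walk on $T^-$, killed at $x^-$, returns to $x$ at time $2t$. This is a moment sequence, and it is at most $P_x[X_{2t}=x]=O(\phi(t))$.
\end{proof}

\begin{proposition}\label{big}
As $t\to\infty$, the following holds.
\begin{enumerate}[\upshape(i)]
\item For $\ell\ge1$ and $x,y\in T$ with $|x|,|y|<\ell$,
\[
k_t(x,y)=\sum_{|z|=\ell}g(x,z^-)\,g(y,z^-)\,a_z(t)+o(U_t).
\]
\item We have $a_o(t)\sim F_o^2\sum_ia_i(t)\sim\beta_o^2\,U_t$.
\item For $z\ne o$,
\[
P_o[X_t\in T_z\mid X_{2t}=o]=\frac{g(o,z^-)^2\,a_z(t)}{U_t}+o(1).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $D$ be the finite set of vertices in generations less than $\ell$, and fix $y\in D$. For $x\in D$, let $J(x)$ be the set of children of $x$ in generation $\ell$. We condition on the first step and, if it leads to $z\in J(x)$, on the time of the return to $x$. With $u_n:=0$ for $n<0$, this gives for all $n\ge0$
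\begin{equation}\label{system}
\deg(x)\,u_n(x,y)=1_{\{n=0,\,x=y\}}+\sum_{x'\in D,\ x'\sim x}u_{n-1}(x',y)+\sum_{z\in J(x)}\sum_{j\ge0}a_z(j)\,u_{n-2-2j}(x,y).
\end{equation}
Define a matrix $\Lambda$ on $D$ by
\[
(\Lambda v)(x):=\Big(\deg(x)-\sum_{z\in J(x)}F_z\Big)v(x)-\sum_{x'\in D,\ x'\sim x}v(x').
\]
Summing \eqref{system} over $n$ shows that the restriction of $g$ to $D\times D$ is the inverse of $\Lambda$.

Next, add the equations \eqref{system} for $n=2t$ and $n=2t+1$. The last term becomes a sum of convolutions of $a_z$ with $k_\cdot(x,y)$, evaluated at $t-1$. By Lemma~\ref{member}, a shift of $t$ by one changes each sequence by $o(\phi(t))$. Lemma~\ref{conv} therefore yields
\[
\big(\Lambda k_t(\cdot,y)\big)(x)=\sum_{z\in J(x)}a_z(t)\,g(x,y)+o(\phi(t)).
\]
Applying $\Lambda^{-1}$ proves (i), since $\phi(t)=\deg(o)U_t$.

(ii) Taking $\ell=1$ in (i) gives $\sum_ia_i(t)\sim\sigma_o^2U_t$. Lemma~\ref{conv}, applied to \eqref{firststep}, gives
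\[
(Z_o+1)\,a_o(t)=\sum_i\big(F_i\,a_o(t)+F_o\,a_i(t)\big)+o(\phi(t)).
\]
By \eqref{Frec}, we have $Z_o+1-\sum_iF_i=1/F_o$ and $F_o\sigma_o=\beta_o>0$. The claim follows.

(iii) Write $\mu_t(z)$ for the conditional probability, and fix $n<t$. For $i,j\le n$ with the parity of $|z^-|$, consider the following event. The walk is at $z^-$ at the times $i$ and $2t-j$, it stays in $T_z$ in between, and $X_{2t}=o$. These events are disjoint and imply $X_t\in T_z$. Their probabilities are
\[
\deg(o)\,u_i(o,z^-)\,u_j(o,z^-)\,a_z\big(t-1-\tfrac{i+j}2\big).
\]
Since $a_z$ is non-increasing, $\mu_t(z)\ge\big(\sum_{i\le n}u_i(o,z^-)\big)^2a_z(t)/U_t$. The ratio $a_z(t)/U_t$ is bounded and $n$ is arbitrary, so
\[
\mu_t(z)\ge g(o,z^-)^2a_z(t)/U_t-o(1).
\]
Summed over the generation of $z$, the left-hand sides give at most one, while the right-hand sides give $1-o(1)$ by (i). Hence each of the inequalities is an equality up to $o(1)$.
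\end{proof}

\section{Proof of Theorems~\ref{main}, \ref{kernel} and \ref{ER}}\label{sec:proofs}

The core of the argument is the following rigidity theorem. It will be applied to the conditional Laplace exponent, given the tree, of a subsequential limit of $a_o(t)/b_t$. No integrability is assumed.

\begin{theorem}\label{rigid}
Let $\psi:\TT\times(0,\infty)\to[0,\infty)$ be measurable, and non-decreasing and concave in its second argument. Suppose that, for $\PP$-almost every $T$,
\begin{equation}\label{fe}
\psi(T,\lambda)=\sum_{i=1}^{Z_o}\psi(T_i,F_o^2\lambda)\qquad\text{for all }\lambda>0.
\end{equation}
Then there is a constant $c_*\ge0$ such that, almost surely, $\psi(T,\lambda)=c_*\beta_o\sqrt\lambda$ for all $\lambda>0$.
\end{theorem}

\begin{proof}
Almost surely, \eqref{fe} holds for all subtrees $T_x$. By iteration, $\psi$ vanishes on finite trees, and
\begin{equation}\label{iter}
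\psi(T,\lambda)=\sum_{x\in L}\psi(T_x,\Pi_x^2\lambda)\qquad\text{for every cut }L.
\end{equation}
If $L$ is only a finite antichain, the left-hand side is at least the right-hand side.

\medskip\noindent
\emph{Step 1. There is $C_2$ such that $\EE[\psi(T,\lambda)\wedge1]\le C_2\sqrt\lambda$ for all $\lambda>0$.}

Let $B_N$ be as in Lemma~\ref{explore}. Then $\psi(T,1)\ge\sum_{x\in B_N}\psi(T_x,\eta^2/N^2)$, and therefore
\[
\EE\big[e^{-\psi(T,1)};\ \#B_N\ge\eta N\big]\le\Big(\EE\,e^{-\psi(T,\eta^2/N^2)}\Big)^{\eta N}.
\]
Since $\psi(T,1)$ is finite, Lemma~\ref{explore}(iii) shows that the left-hand side stays bounded away from zero as $N\to\infty$. Hence $1-\EE\,e^{-\psi(T,\eta^2/N^2)}=O(1/N)$. The claim follows from $u\wedge1\le2(1-e^{-u})$ and monotonicity in $\lambda$.

\medskip\noindent
\emph{Step 2. There is $C_3$ such that, almost surely, $\psi(T,\lambda)\le C_3\beta_o\sqrt\lambda$ for all $\lambda>0$.}

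We use \eqref{iter} for the cut $L_n$, the subadditivity of $u\mapsto u\wedge1$, and Lemma~\ref{line} with $\chi(T,r)=\psi(T,\lambda r^2)\wedge1$. With $C_3:=C_1C_2$, this gives
\[
\EE[\psi(T,\lambda)\wedge1\mid\cF_n]\le C_3\sqrt\lambda\;\EE[\beta_o\mid\cF_n].
\]
Let $n\to\infty$. By martingale convergence and continuity in $\lambda$, almost surely $\psi(T,\lambda)\wedge1\le C_3\beta_o\sqrt\lambda$ for all $\lambda$. If $\lambda<C_3^{-2}$, the right-hand side is less than one, so the truncation can be dropped.

For general $\lambda$, Lemma~\ref{shield} provides a generation $n$ in which all vertices satisfy $\Pi_x^2\lambda<C_3^{-2}$. Then \eqref{iter} and \eqref{flow} give
\[
\psi(T,\lambda)\le C_3\sqrt\lambda\sum_{|x|=n}\Pi_x\beta_x=C_3\beta_o\sqrt\lambda .
\]

\medskip\noindent
\emph{Step 3. A bounded harmonic function of finite energy.}

For infinite $T$ and $s\in\mathbb R$, put
\[
h(T,s):=e^{-s}\,\psi\big(T,e^{2s}/\beta_o^2\big).
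\]
We have to show that $h$ is constant, which is a statement of Choquet--Deny type \cite{CD}. By Step 2, $0\le h\le C_3$. By monotonicity and concavity of $\psi$, the function $e^sh(T,s)$ is non-decreasing and $e^{-s}h(T,s)$ is non-increasing in $s$. So $h(T,\cdot)$ is Lipschitz with constant $C_3$. Since $F_o/\beta_o=\theta_i/\beta_i$, equation \eqref{fe} becomes
\begin{equation}\label{harmonic}
h(T,s)=\sum_{i:\,\theta_i>0}\theta_i\,h(T_i,s+\log\theta_i).
\end{equation}

Let $T^0,T^1,\dots$ be the chain of Lemma~\ref{invariant}, started from $\QQ$, and write $\mathbf P$ and $\mathbf E$ for its law and expectation. Let $e^{-\zeta_n}$ be the value of $\theta_i$ used in the $n$th step, and put $\zeta:=\zeta_1$. The entropy $-\sum_i\theta_i\log\theta_i$ is at most $\log Z_o$, and it is positive when the root has two infinite subtrees. Hence $0<\mathbf E\zeta<\infty$.

By \eqref{harmonic}, $h(T^0,s)$ is the conditional mean of $h(T^1,s-\zeta)$ given $T^0$. Together with stationarity, this gives
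\begin{align}
\mathbf E\big[h(T^1,s-\zeta)-h(T^1,s)\big]&=0,\label{mom1}\\
\mathbf E\big[h(T^1,s-\zeta)^2-h(T^1,s)^2\big]&=\mathbf E\big[\big(h(T^1,s-\zeta)-h(T^0,s)\big)^2\big].\label{mom2}
\end{align}
We integrate these identities in $s$ over a bounded interval. On the left-hand sides, only two intervals of length $\zeta$ at the endpoints survive. From \eqref{mom1} we conclude that
\begin{equation}\label{flux}
c_*:=\frac1{\mathbf E\zeta}\,\mathbf E\int_{-\zeta}^0h(T^1,s+u)\,du
\end{equation}
does not depend on $s$. From \eqref{mom2} we conclude that
\begin{equation}\label{energy}
\mathbf E\int_{\mathbb R}\big(h(T^1,s-\zeta)-h(T^0,s)\big)^2\,ds\le C_3^2\,\mathbf E\zeta<\infty .
\end{equation}

\medskip\noindent
\emph{Step 4. For $\PP_\infty$-almost every $T$, we have $h(T,s)\to c_*$ as $s\to-\infty$.}

For functions on $\mathbb R$, write $H\approx H'$ if $H(s)-H'(s)\to0$ as $s\to-\infty$. A square-integrable Lipschitz function vanishes at infinity. So \eqref{energy} shows that $h(T,\cdot)\approx h(T_i,\cdot+\log\theta_i)$ for almost every infinite $T$ and each of its infinite subtrees $T_i$. In terms of $H_T(s):=h(T,s+\log\beta_o)$, this reads
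\begin{equation}\label{equiv}
H_T\approx H_{T_i}(\cdot+\log F_o).
\end{equation}

The shift in \eqref{equiv} is the same for all $i$. Condition on the event that $Z_o\ge2$ and that $T_1$ and $T_2$ are infinite, which has positive probability. Then $T_1$ and $T_2$ are independent with law $\PP_\infty$, and $H_{T_1}\approx H_{T_2}$. By Fubini's theorem, there is a deterministic bounded Lipschitz function $H$ such that $H_T\approx H$ for almost every infinite $T$.

The set of $u\in\mathbb R$ with $H(\cdot+u)\approx H$ is a group, and it is closed because $H$ is Lipschitz. By \eqref{equiv}, it contains $\log F_o$ for almost every infinite $T$. Since $p_0+p_1>0$, the root has exactly one infinite subtree with positive probability, and in that case $1/\beta_o=1+1/\beta_i$ for this subtree. Repeating this $n$ times shows that $0<\beta_o\le1/n$ with positive probability. The group thus contains arbitrarily small non-zero numbers, and so it equals $\mathbb R$.

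Consequently, for almost every infinite $T$ and every $u\in\mathbb R$, we have $h(T,s+u)-H(s)\to0$ as $s\to-\infty$. Dominated convergence in \eqref{flux} now gives $H(s)\to c_*$, which proves the claim.

\medskip\noindent
\emph{Step 5. Conclusion.}

The variable $\exp(-\zeta_1-\dots-\zeta_n)$ is the harmonic measure of a vertex in generation $n$ of $T^0$. It tends to zero almost surely by \eqref{harm} and Lemma~\ref{shield}. Iterating \eqref{harmonic} and using stationarity, we find for all $s\in\mathbb R$ and $A>0$ that
\[
\mathbf E\,|h(T^0,s)-c_*|\le\mathbf E\sup_{u\le-A}|h(T^0,u)-c_*|+C_3\,\mathbf P[\zeta_1+\dots+\zeta_n<s+A].
\]
Let $n\to\infty$ and then $A\to\infty$. By Step 4, the right-hand side tends to zero. Hence, almost surely, $h(T,s)=c_*$ for all $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The function $b\mapsto\EE_\infty\exp(-U_t/(2b))$ increases strictly and continuously from $0$ to $1$, so $b_t$ is well defined. By \eqref{bounds} and dominated convergence,
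\[
\exp(-2Ct^{1/3})\le b_t\le\exp(-ct^{1/3}/2)\qquad\text{for large }t.
\]

Put $Y_t(T):=a_o(t)/b_t$. On a finite tree $a_o(t)$ decays exponentially, so that $Y_t(T)\to0$. On almost every infinite tree, Proposition~\ref{big}(ii) gives
\begin{equation}\label{Yrec}
Y_t(T)\sim F_o^2\sum_iY_t(T_i)\sim\beta_o^2\,\frac{U_t}{b_t}.
\end{equation}
The laws of $(T,Y_t)$ under $\PP$ are tight on $\TT\times[0,\infty]$. Consider a subsequence along which they converge, say to the law of $(T,Y)$. Let $\varphi(T,\lambda)$, $\lambda>0$, be the Laplace transform of the conditional law of $Y$ given $T$, with $e^{-\infty}:=0$. It equals one on finite trees.

Given $Z_o$, the pairs $(T_i,Y_t(T_i))$ are independent. They therefore converge jointly to independent copies of $(T,Y)$. For bounded measurable $\chi$ and $\lambda>0$, the first relation in \eqref{Yrec} yields
\[
\EE[\chi(T)\varphi(T,\lambda)]=\lim\EE\Big[\chi(T)\exp\Big(-\lambda F_o^2\sum_iY_t(T_i)\Big)\Big]=\EE\Big[\chi(T)\prod_i\varphi(T_i,F_o^2\lambda)\Big].
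\]
Here we used that test functions need only be measurable in the trees. By continuity in $\lambda$, almost surely
\begin{equation}\label{product}
\varphi(T,\lambda)=\prod_i\varphi(T_i,F_o^2\lambda)\qquad\text{for all }\lambda>0.
\end{equation}
In the same way, the second relation in \eqref{Yrec} and the definition of $b_t$ give
\begin{equation}\label{norm}
\EE_\infty\,\varphi\big(T,1/(2\beta_o^2)\big)=e^{-1}.
\end{equation}

The function $\varphi(T,\cdot)$ either vanishes identically or is positive, non-increasing and log-convex. By \eqref{product}, the probability of the second alternative is a fixed point of $f$, so it equals $q$ or $1$. If it were $q$, then $\varphi$ would vanish on almost every infinite tree, contrary to \eqref{norm}. Thus $\psi:=-\log\varphi$ is almost surely finite, and Theorem~\ref{rigid} applies to it. We get $\varphi(T,\lambda)=\exp(-c_*\beta_o\sqrt\lambda)$, and \eqref{norm} forces $c_*=\sqrt2$.

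Since $\exp(-\sqrt{2\lambda})$ is the Laplace transform of $\cN^{-2}$, the limit does not depend on the subsequence, and
\begin{equation}\label{Ylim}
\frac{a_o(t)}{b_t}\longrightarrow\beta_o^2\,\cN^{-2}\qquad\text{stably under }\PP .
\end{equation}
The theorem follows from \eqref{Ylim} and \eqref{Yrec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kernel}]
Fix $\ell\ge1$. Given the vertices of generation $\ell$, their subtrees are independent with law $\PP$. We apply \eqref{Ylim} to each of these subtrees and use \eqref{harm}. This gives
\[
\Big(\frac{g(o,z^-)^2\,a_z(t)}{b_t}\Big)_{|z|=\ell}\longrightarrow\big(\nu(z)^2\,\cN_z^{-2}\big)_{|z|=\ell}\qquad\text{stably under }\PP_\infty,
\]
where the $\cN_z$ are independent standard Gaussian variables, independent of $T$. Given $T$, the limit has the law of $(M(z))_{|z|=\ell}$.

Now insert this into Proposition~\ref{big}(i) and (iii). The errors $o(U_t)/b_t$ tend to zero in probability, because $U_t/b_t$ is tight. We obtain the joint convergence of all entries of \eqref{limk} with $|x|,|y|<\ell$ and of all entries of \eqref{limb} with $|z|=\ell$. The entries of \eqref{limb} with $|z|<\ell$ are sums of the latter, up to the conditional probability of $|X_t|<\ell$. That probability tends to zero by parts (i) and (iii) of the proposition. Since $\ell$ is arbitrary, the proof is complete.
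\end{proof}

\begin{proof}[Proof of Theorem~\ref{ER}]
We first localise the return probability. In any locally finite graph, let $\tau$ be the first time at which the walk from $v$ is at distance $r\ge1$ from $v$, and put $e(y):=P_v[\tau<\infty,\,X_\tau=y]$. Reversibility gives $\sum_yP_y[X_s=v]\le\deg(v)$ for every $s$. By the Markov property at $\tau$,
\begin{equation}\label{local}
P_v[X_{2t}=v,\ \tau\le2t]\le2t\,\deg(v)\,\max_ye(y).
\end{equation}
Both $e$ and the probability $P_v[X_{2t}=v,\ \tau>2t]$ depend only on the ball of radius $r$ around $v$. If two rooted graphs have the same ball, their values of $U_t$ therefore differ by at most $2t\max_ye(y)$. On almost every infinite Galton--Watson tree, \eqref{harm} and Lemma~\ref{shield} give
\[
\max_{|y|=r}e(y)\le\max_{|y|=r}g(o,y^-)\le e^{-c_2r}/\beta_o\qquad\text{for large }r.
\]

Let $r:=\lfloor\varepsilon\log n\rfloor$ with $\varepsilon>0$ small, and let $v_1,v_2$ be independent uniform vertices of $G(n,m/n)$. We use the usual coupling of the breadth-first exploration with a branching process, see \cite{Hof}. It couples the balls of radius $r$ around $v_1$ and $v_2$ with those of two independent Poisson Galton--Watson trees $T^{(1)}$ and $T^{(2)}$, so that they agree with probability $1-o(1)$. Indeed, with high probability at most $n^{1/4}$ vertices are explored, and each of them causes a discrepancy with probability $O(n^{-3/4})$.

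We also use that $\#\mathcal C_n/n\to1-q$ in probability. Up to an event of vanishing probability, finiteness of $T^{(i)}$ implies $v_i\notin\mathcal C_n$. Both events have limiting probability $q$. Hence $\{v_i\in\mathcal C_n\}$ and $\{T^{(i)}\text{ is infinite}\}$ differ by an event of vanishing probability.

Since $t=o(\log^3n)$, we have $b_t=n^{-o(1)}$ and therefore $te^{-c_2r}=o(b_t)$. On $\{v_i\in\mathcal C_n\}$ it follows that $\big(U_t(v_i)-U_t(T^{(i)})\big)/b_t\to0$ in probability. Let $\chi$ be a bounded Lipschitz function, and let $\bar\chi$ be the mean of $\chi(\cN^{-2})$. By Theorem~\ref{main}, the first and second moments of
\[
\frac1n\sum_{v\in\mathcal C_n}\chi\big(U_t(v)/b_t\big)
\]
converge to $(1-q)\bar\chi$ and to its square. Chebyshev's inequality completes the proof.
\end{proof}

\appendix
\section{On the quenched bounds}\label{app}

We derive \eqref{bounds}. The trapping argument for the lower bound is well known, compare \cite{Piau,Vir}.

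\begin{lemma}
There are deterministic constants $c,C>0$ such that \eqref{bounds} holds $\PP_\infty$-almost surely.
\end{lemma}

\begin{proof}
By \cite{HMT}, we have $R_t\le\exp(-c't^{1/3})$ for some $c'>0$ and all large $t$. Markov's inequality and the Borel--Cantelli lemma give the upper bound with $c=c'/2$.

For the lower bound, choose $j_1\ge1$ with $\vartheta:=p_{j_1}p_0^{j_1-1}>0$, where $0^0:=1$. A \emph{pipe} of length $L$ consists of vertices $x_1,\dots,x_L$, each having $j_1$ children, together with their last $j_1-1$ children. We require that these last children are leaves and that $x_{i+1}$ is the first child of $x_i$. A given vertex starts a pipe of length $L$ with probability $\vartheta^L$.

The vertices all of whose strict ancestors have at most $j_0$ children form a Galton--Watson tree with bounded offspring and mean $m_0>1$. With positive probability, it has at least $m_0^{r/2}$ vertices in generation $r$ for all large $r$. Fix an integer $A$ with $m_0^{A/2}\vartheta>1$. By the Borel--Cantelli lemma, the following event $\mathcal A$ has positive probability: for all large $L$, one of these vertices in generation $AL$ starts a pipe of length $L$.

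The probability $s$ that no subtree $T_v$ belongs to $\mathcal A$ satisfies $s<1$ and $s\le f(s)$. Hence $s\le q$. Since finite trees are not in $\mathcal A$, almost every infinite tree has a vertex $v$ with $T_v\in\mathcal A$.

Let $S\subseteq T_v$ be one of the pipes of length $L$ obtained in this way. Consider the function that equals $\sin(\pi i/(L+1))$ at $x_i$ and at its leaves in $S$, and vanishes off $S$. Its Dirichlet energy is at most $\pi^2/(L+1)$, and its squared norm with degree weights is at least $L+1$. The transition matrix restricted to $S$ therefore has an eigenvalue of at least $1-\pi^2/(L+1)^2$. Taking the trace of its $2t$-th power, we find for large $L$ a vertex $y\in S$ with
\[
P_y[X_{2t}=y]\ge\frac1{j_1L}\Big(1-\frac{\pi^2}{(L+1)^2}\Big)^{2t}.
\]
The walk follows the geodesic from $o$ to $y$, and later from $y$ to $o$, with probability at least $c(T)\,(j_0+j_1+1)^{-2(A+1)L}$, where $c(T)>0$ does not depend on $L$. Finally, $P_o[X_{2t}=o]\ge P_o[X_{2t+2|y|}=o]$, because even return probabilities are non-increasing. The choice $L=\lceil t^{1/3}\rceil$ gives the lower bound.
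\end{proof}

\end{document}
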